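\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\pa}{\partial}
\newcommand{\F}{\mathbf F}
\newcommand{\G}{\mathbf G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\rot}{rot}
\DeclareMathOperator{\sech}{sech}

\title{Existence of Bickley jets\\ for the steady Navier-Stokes equations in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct smooth steady Navier-Stokes flows in $\R^2$, driven by compactly supported forces with any prescribed nonzero total, that behave at infinity like the Schlichting-Bickley jet. The velocity is of order $|X|^{-1/3}$ in a region of width $|X|^{2/3}$, and of order $|X|^{-2/3}$ elsewhere. These flows obey the two-term expansion predicted by Guillod and Wittwer, with error $O(|X|^{-1})$, and they persist for a family of mirror-symmetric forces of finite codimension. We also obtain flows with several jets and zero total force. To our knowledge, these are the first exact solutions for which the $|X|^{-1/3}$ law is proved.
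\end{abstract}

\section{Introduction and main result}

This paper deals with the far field of solutions to
\begin{equation}\label{NS}
\begin{cases}
-\Delta u+u\cdot\nabla u+\nabla p=\F,\qquad \dv u=0, & X\in\R^2,\\
u(X)\to0, & |X|\to\infty .
\end{cases}
\end{equation}
Here $u$ is the velocity, $p$ is the pressure, and the force $\F$ is smooth and compactly supported. We identify $X=(X_1,X_2)$ with $X_1+iX_2$.

\medskip\noindent
Planar steady flows with finite Dirichlet integral go back to Leray \cite{Le}. They converge uniformly to a constant at infinity \cite{GiWe,KPR}. When this constant is not zero, the far field is governed by the Oseen system, and there is a perturbative existence theory \cite{FiSm,Ga,GKR}. When it is zero, the linearization is the Stokes system, whose fundamental solution grows logarithmically. Much less is then known than in three dimensions, where small flows are asymptotic to Landau jets \cite{KoSv}. The planar solutions whose decay is understood are built under smallness and symmetry assumptions \cite{Ya}, or near rotating flows \cite{HiWi,GHM}. They are all $O(|X|^{-1})$. Such flows carry no momentum to infinity: by \eqref{momentum} below, $u=o(|X|^{-1/2})$ implies $\int\F=0$.

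\medskip\noindent
If $\int\F=J\mathbf e_1$ with $J>0$, boundary layer theory predicts the plane jet of Schlichting \cite{Sch} and Bickley \cite{Bi}:
\begin{equation}\label{bickley}
u_1\approx\Big(\frac{3J^2}{32X_1}\Big)^{1/3}\sech^2\Big(\Big(\frac J{48}\Big)^{1/3}\frac{X_2}{X_1^{2/3}}\Big),\qquad X_1\to+\infty .
\end{equation}
Guillod and Wittwer \cite{GuWi} matched this profile with the potential flow that it entrains. They obtained a two-term formal expansion, valid in all directions, and confirmed it numerically. They conjectured that it describes true solutions for a large class of data, the expected error being $O(|X|^{-1})$; see also the survey \cite{Gui}. We are not aware of a single exact solution for which this behaviour had been established. Our aim is to construct such solutions.

\medskip\noindent
The difficulty is that the local Reynolds number of the jet grows like $X_1^{1/3}$, while its profile has inflection points and is unstable for the time-dependent equations. Our starting point is an idea of Gerard-Varet and Maekawa \cite{GM}, who proved the Sobolev stability of steady shear flows of Prandtl type. In a steady problem the phase speed is zero. For a positive profile $U$, the Rayleigh operator is then definite, whatever the sign of $U''$, because
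\begin{equation}\label{factor}
U\varphi''-U''\varphi=\big(U^2(\varphi/U)'\big)' .
\end{equation}
One can therefore estimate the inviscid and viscous parts of the Orr-Sommerfeld operator separately, and combine the results. Related quotient estimates underlie the justification of steady Prandtl expansions \cite{GuIy,GaZh,IyMa}, and the analysis of Couette-Poiseuille flows in \cite{GGKRS}, which builds on an argument of McLeod. All these works concern unidirectional flows along walls. In our problem the profile decays exponentially at the edge of the jet, and the entrained fluid there moves upstream.

\medskip\noindent
To state the result, fix an integer $n\ge1$, the number of jets. Let $\mathbb D_n$ be the group generated by the reflections in the lines $\arg X\in\frac\pi n\mathbb Z$. A vector field is called \emph{symmetric} if $u(\mathsf RX)=\mathsf Ru(X)$ for all $\mathsf R\in\mathbb D_n$. For $n=1$, this is mirror symmetry about the $X_1$-axis. For $J>0$ and $|\arg X|\le\pi/n$, set
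\begin{equation}\label{profile}
\begin{gathered}
x+iy=\Big(\frac{9J}{16}X\Big)^{1/3},\qquad \theta_0=\frac\pi{3n},\qquad\sigma=\tan\theta_0,\qquad\gamma=\frac2\sigma,\\
\Psi=xf(y)+g(y),\qquad f=2\tanh y,\qquad g=-\gamma y+\frac{3\gamma}4(yf'+f).
\end{gathered}
\end{equation}
We write $\nabla^\perp=(\pa_{X_2},-\pa_{X_1})$ and $B_R=\{|X|<R\}$.

\begin{theorem}\label{main}
Let $n\ge1$ and $J>0$. There exist a symmetric force $\F_*\in C_c^\infty(\R^2)^2$ and a finite-dimensional space $\mathcal E$ of symmetric fields in $C_c^\infty(\R^2)^2$ with the following property. For every $R>0$ there is $\epsilon>0$ such that, for every symmetric $\G\in C_c^\infty(B_R)^2$ with $\|\G\|_{H^1}\le\epsilon$, one can find $\mathbf E(\G)\in\mathcal E$ for which \eqref{NS} with
\[
\F=\F_*+\G+\mathbf E(\G)
\]
has a smooth symmetric solution satisfying $\nabla u\in L^2(\R^2)$ and
\begin{equation}\label{asymp}
|u(X)-\nabla^\perp\Psi(X)|\le\frac C{|X|},\qquad |X|\ge1,\quad|\arg X|\le\frac\pi n .
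\end{equation}
The map $\mathbf E$ is Lipschitz for the $H^1$ norm, and $\mathbf E(0)=0$. If $n=1$ then $\int\F=J\mathbf e_1$. If $n\ge2$ then $\int\F=0$.
\end{theorem}

\begin{remark}
Near the positive axis, $\nabla^\perp\Psi$ reduces to \eqref{bickley} at leading order. Away from the jets, it is exponentially close to a potential flow whose speed is a multiple of $|X|^{-2/3}$. In particular, $u\in L^q(\R^2)$ if and only if $q>5$.
\end{remark}

\begin{remark}
The case $n\ge2$ shows that a finite Dirichlet integral, zero total force and any finite number of mirror symmetries do not imply decay faster than $|X|^{-1/3}$. This applies to the doubly symmetric class in which solutions vanishing at infinity are constructed in \cite{Ga,PiRu}. A far field with two opposite jets is discussed, formally and numerically, in \cite{Gui}.
\end{remark}

\begin{remark}
The scaling $u\mapsto\lambda u(\lambda X)$ multiplies $J$ by $\lambda$ and shrinks the support of $\F$ by the same factor. Hence, outside any obstacle containing a neighbourhood of the origin, and for all large $J$, the unforced equations have a solution satisfying \eqref{asymp}, for suitable boundary data.
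\end{remark}

\begin{remark}
Take $R$ large and $\G$ in a complement of $\mathcal E$. The forces in Theorem \ref{main} then form a Lipschitz graph of finite codimension among symmetric forces supported in $B_R$. This is the sense in which we confirm the conjecture of \cite{GuWi}. We do not prove that these forces fill an open set, nor that every solution with nonzero total force is a jet. Non-symmetric flows are not treated.
\end{remark}

\noindent
The proof is organized as follows. In Section \ref{s:pre} we pass, as in \cite{GuWi}, to the conformal variable $x+iy$, in which the jet has constant width. An approximate solution is built in Section \ref{s:app}. In terms of the stream function $\phi$ of the perturbation and of $W=\Delta\phi$, the main part of the linearized operator turns out to be
\[
-\dv(\sech^2y\,\nabla M)+x\,\pa_x(f'W-f'''\phi),\qquad M=\cosh^2y\;W+6\phi .
\]
The second term is the Rayleigh operator of the profile $U=f'$, with the large factor $x$. The linear result is stated in Section \ref{s:lin}.

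In Section \ref{s:ray} we use the definiteness of the Rayleigh operator to show that $\pa_x\phi$ is small. This removes the wavelengths comparable to the width of the jet, at which the time-dependent problem is unstable. We then test the equation with $M$, instead of performing the Rayleigh-Airy iteration of \cite{GM}. The viscous term gives a square, and the Rayleigh term gives an $x$-derivative, up to controlled errors. For large $y$, $M$ behaves like Rayleigh's classical multiplier $W/f'''$, which is insensitive to the reversal of the flow. What remains is a one-dimensional quadratic form, which we diagonalize with Legendre polynomials in Section \ref{s:pra}. The two estimates are combined in Section \ref{s:os}, and Theorem \ref{main} is proved in Section \ref{s:non}.

\section{Preliminaries}\label{s:pre}

By scaling, we may take $J=16/9$. We denote the $L^2$ norm by $\|\cdot\|$. Unless otherwise stated, constants depend only on $n$. Set
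\[
w=\cosh y,\qquad V=4-3f' .
\]
We will use the identities
\begin{equation}\label{id}
f'=2w^{-2},\quad (w^2)'=fw^2,\quad f^2=4-2f',\quad f''=-ff',\quad f'''=Vf' .
\end{equation}
For a function $\varphi(y)$, introduce the von Mises unknown $v=\varphi'+f\varphi=f'(\varphi/f')'$. Then \eqref{id} gives
\begin{equation}\label{idv}
w^{-2}(w^2\varphi''+6\varphi)'=\varphi'''+f\varphi''+3f'\varphi'=v''+f'v,\qquad f'(\varphi''-V\varphi)=(f'v)' .
\end{equation}
The last identity is \eqref{factor}. In the variable $t=\tanh y$ we have $dt=w^{-2}dy$, and $-w^2\pa_y^2$ becomes the Legendre operator
\[
\Lambda=-\pa_t(1-t^2)\pa_t .
\]
Recall that $\Lambda v=\mu v$ has a nonzero bounded solution on $(-1,1)$ only if $\mu=\ell(\ell+1)$ for an integer $\ell\ge0$. The even Legendre polynomials form an orthogonal basis of $L^2(0,1)$, with eigenvalues $0,6,20,\dots$

\begin{lemma}\label{l:1d}
Let $h(0)=0$ and $h'\in L^2(\R_+)$. Then $\|h/w\|\le\|h/y\|\le2\|h'\|$. If moreover $h$ has bounded support, then
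\begin{equation}\label{1d}
\|wh\|\le\|wh'\|,\qquad\int_0^\infty h'^2+(V-2)h^2\ge\frac16\int_0^\infty h'^2+h^2 .
\end{equation}
\end{lemma}

\begin{proof}
The first claim is Hardy's inequality. For the others we may take $h\in C_c^\infty(0,\infty)$. An integration by parts gives $\|wh'\|^2=\|(wh)'\|^2+\|wh\|^2$. Next, $e=\tanh y\sech y$ is positive on $\R_+$ and solves $-e''+Ve=3e$. Hence
\[
\int h'^2+(V-3)h^2=\int e^2\big((h/e)'\big)^2\ge0 .
\]
Thus $\int h'^2+(V-2)h^2$ is at least $\|h\|^2$. As $V\ge-2$, it is also at least $\|h'\|^2-4\|h\|^2$. We combine these two bounds with weights $5/6$ and $1/6$.
\end{proof}

We now reformulate the problem. Call a scalar function \emph{odd} if it changes sign under each reflection of $\mathbb D_n$. If $\psi$ is odd, then $u=\nabla^\perp\psi$ is symmetric. Write $\{A,B\}=\pa_2A\,\pa_1B-\pa_1A\,\pa_2B$ and $\rot\F=\pa_2F_1-\pa_1F_2$. The differential equations in \eqref{NS} are equivalent to
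\begin{equation}\label{vort}
\mathcal V(\psi):=-\Delta_X^2\psi+\{\psi,\Delta_X\psi\}_X=\rot\F .
\end{equation}
An odd function in $C_c^\infty(\R^2)$ has zero mean, so it equals $\rot\F$ for some $\F\in C_c^\infty(\R^2)^2$. Averaging over $\mathbb D_n$, we can take $\F$ symmetric.

Let $X=\zeta^3$ with $\zeta=x+iy=re^{i\theta}$. The sector $0<\arg X<\pi/n$ corresponds to
\[
\Sigma=\{0<y<\sigma x\},\qquad 0<\sigma\le\sqrt3 .
\]
From now on, $\nabla$, $\Delta$ and $\{\cdot,\cdot\}$ refer to $(x,y)$. The Laplacian and the bracket in $X$ are $(9r^4)^{-1}$ times those in $\zeta$. Therefore $81r^8\,\mathcal V(\psi)=\cN(\psi)$, where, with $W=\Delta\psi$,
\begin{equation}\label{N}
\cN(\psi)=-\Delta W+\frac8{r^2}(xW_x+yW_y)-\frac{16}{r^2}W+\{\psi,W\}-\frac4{r^2}(x\psi_y-y\psi_x)W .
\end{equation}
Suppose that $\psi$ is locally $H^4$ up to the sides of $\Sigma$, and that $\psi=\Delta\psi=0$ there. Then its odd extension to the $X$-plane is locally $H^4$ away from the origin, and $\mathcal V$ commutes with this extension.

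\section{Approximate solution}\label{s:app}

\begin{proposition}\label{p:app}
There is a smooth function $\psi_a$ on $\overline\Sigma\cap\{x\ge1\}$ such that $\psi_a$ and $W_a=\Delta\psi_a$ vanish on both sides of $\Sigma$, and
\begin{gather}
|\nabla(\psi_a-\Psi)|\le\frac Cx,\qquad\sum_{j=0,1}|\nabla^j(W_a-xf''-g'')|\le\frac Cx\,e^{-3y/2},\label{app1}\\
|\cN(\psi_a)|\le\frac C{x^2}\,e^{-3y/2}.\label{app2}
\end{gather}
\end{proposition}

\begin{proof}
Let $\mathcal S$ be the class of smooth functions on $\R$ each of whose derivatives, including the function itself, is $O(y^me^{-2y})$ as $y\to+\infty$ for some $m$. Let $G$ be odd in $y$, with $G-G_\infty\in\mathcal S$ for some constant $G_\infty$. We will choose $G$ below. With $\beta=3\gamma/(2\theta_0)$, define
\begin{align*}
\psi_b&=xf+g-\beta\theta+\frac{G-G_\infty\tanh y}x+G_\infty\frac{x\tanh y-y/\sigma}{r^2},\\
H&=2x-\gamma y+\beta(\theta_0-\theta)+G_\infty\frac{x-y/\sigma}{r^2}.
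\end{align*}
The function $\psi_b$ is odd in $y$. The function $H$ is harmonic and vanishes on $y=\sigma x$. The difference $\psi_b-H$ is a sum of functions of $\mathcal S$ multiplied by $x$, $1$, $x^{-1}$ or $x/r^2$. Taylor expansion in $y/x$ gives, in $\Sigma\cap\{x\ge1\}$,
\begin{align*}
\psi_b&=xf+g+x^{-1}(G-\beta y)+O\big(x^{-2}(1+y)^3\big),\\
\Delta\psi_b&=xf''+g''+x^{-1}G''+O\big(x^{-3}(1+y)^me^{-2y}\big).
\end{align*}
These expansions may be differentiated, and each $x$-derivative gains a factor $x^{-1}$. Every term of \eqref{N} contains $W$ or a derivative of $W$. Hence
\[
\cN(\psi_b)=xN_1+N_0+x^{-1}N_{-1}+O(x^{-2}e^{-3y/2}),
\]
where, with $v=G'+fG$,
\[
N_1=-(f'''+ff''+f'^2)',\quad N_0=-(g'''+fg''+3f'g')',\quad N_{-1}=-(v''+2f'v)'+S_0 .
\]
Here $S_0\in\mathcal S$ is odd in $y$ and does not depend on $G$.

By \eqref{id}, $N_1=0$. The function $h=yf'+f$ satisfies $h'+fh=4$, so \eqref{idv} gives $h'''+fh''+3f'h'=4f'$. The same operator maps $y$ to $3f'$. Thus $N_0=0$.

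To cancel $N_{-1}$, we solve
\[
v''+2f'v=-\int_y^\infty S_0 ,
\]
whose right side is even and belongs to $\mathcal S$. Since $f'$ decays exponentially, every solution grows at most linearly, and is thus of the form $Ay+B$ modulo $\mathcal S$. For the nonzero even solution of the homogeneous equation we have $A\ne0$, since otherwise it would be a bounded solution of $\Lambda v=4v$. Hence the inhomogeneous equation has an even solution with $v-B\in\mathcal S$. We take $G=w^{-2}\int_0^yw^2v$. It is odd and satisfies $G'+fG=v$. Moreover $(w^2(G-B/2))'=w^2(v-Bf/2)$ grows at most polynomially, so $G-B/2\in\mathcal S$.

Finally, fix a smooth cut-off $\eta$ with values in $[0,1]$, such that $\eta(s)=1$ for $s\le1/4$ and $\eta(s)=0$ for $s\ge1/2$. Set
\[
\psi_a=H+\eta\big(y/(\sigma x)\big)(\psi_b-H).
\]
The boundary conditions hold, because $\psi_a=\psi_b$ near $y=0$ and $\psi_a=H$ near $y=\sigma x$. The errors due to the cut-off are $O(x^me^{-2y})$ and are supported in $y\ge\sigma x/4$. They are therefore absorbed in \eqref{app1} and \eqref{app2}.
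\end{proof}

\section{Linear result}\label{s:lin}

We only need to solve the equation for large $x$. It is convenient to continue the linearized operator to all $x\in\R$. Let $\Xi$ be a large parameter. A smooth function $a$ on $\R$ is called \emph{admissible} if
\[
a\ge\Xi,\qquad0\le a'\le1 .
\]
For such $a$, let $D=\{x\in\R,\ 0<y<\sigma a(x)\}$. For $\phi$ defined in $D$, set
\[
W=\Delta\phi,\qquad Z=W-V\phi,\qquad M=w^2W+6\phi,\qquad\cT=a\pa_x-\tfrac32(1-a'),
\]
and
\begin{equation}\label{L}
L\phi=-\dv(w^{-2}\nabla M)+f'\,\cT Z+g'W_x-g'''\phi_x .
\end{equation}
By \eqref{id},
\begin{equation}\label{visc}
-\dv(w^{-2}\nabla M)=-\Delta W-fW_y-4f'W-3f''\phi_y .
\end{equation}
Note that $g'$ and $wg'''$ are bounded.

Our main choice of $a$ is
\begin{equation}\label{a}
a(x)=\Xi\,a_0(x/\Xi),
\end{equation}
where $a_0$ is a fixed smooth function with $0\le a_0'\le1$, $a_0(s)=1$ for $s\le0$, and $a_0(s)=s$ for $s\ge2$. In the region $x\ge2\Xi$ we then have $D=\Sigma$ and $\cT=x\pa_x$. In this region, \eqref{N} gives
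\begin{equation}\label{expand}
\cN(\psi_a+\phi)=\cN(\psi_a)+L\phi+\mathcal R\phi+Q(\phi,\phi),
\end{equation}
where
\[
Q(\phi_1,\phi_2)=\{\phi_1,\Delta\phi_2\}-4r^{-2}(x\pa_y\phi_1-y\pa_x\phi_1)\Delta\phi_2
\]
and $\mathcal R$ is a linear operator satisfying
\begin{equation}\label{R}
|\mathcal R\phi|\le\frac Cx\big(|W|+|\nabla W|+e^{-y}|\nabla\phi|\big).
\end{equation}
Indeed, by \eqref{app1}, up to errors of the form \eqref{R},
\begin{align*}
Q(\psi_a,\phi)&=(xf'+g')W_x-fW_y-4f'W,\\
Q(\phi,\psi_a)&=-(xf'''+g''')\phi_x-3f''\phi_y .
\end{align*}
Adding $-\Delta W$, and using \eqref{visc} and $f'''=Vf'$, we obtain $L\phi$.

Let $\cY$ be the space of functions on $D$ with norm $\|S\|_\cY=\|awS\|$. Let $\cX$ be the Banach space of $\phi\in H^3_{loc}(\overline D)$ such that $\phi=\Delta\phi=0$ on $\pa D$ and
\[
\|\phi\|_\cX=\|a\nabla\phi\|+\|a\nabla\phi\|_{L^\infty}+\|awW\|+\|aw\nabla W\|<\infty .
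\]

\begin{theorem}\label{t:lin}
There are $\Xi_0$ and $C$ such that, for $\Xi\ge\Xi_0$ and $a$ given by \eqref{a}, there is a linear operator $\mathcal G:\cY\to\cX$ with
\[
L\mathcal GS=S,\qquad\|\mathcal GS\|_\cX\le C\|S\|_\cY .
\]
Moreover, $\mathcal G$ is continuous from $\cY$ to $H^4_{loc}(\overline D)$.
\end{theorem}

The theorem rests on an a priori estimate in domains of bounded width.

\begin{proposition}\label{p:apriori}
There are $\Xi_0$ and $C$ with the following property. Let $\Xi\ge\Xi_0$, and let $a$ be admissible with $a'$ compactly supported. Let $W\in H^2\cap H^1_0(D)$, and let $\phi\in H^4\cap H_0^1(D)$ solve $\Delta\phi=W$. Then
\[
\|a\nabla\phi\|+\|awW\|+\|aw\nabla W\|\le C\|awL\phi\| .
\]
\end{proposition}

The regularity assumed here justifies the integrations by parts in Sections \ref{s:ray} and \ref{s:apr}, where we work under these hypotheses. There we write
\[
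S=L\phi,\qquad N=\|aw\nabla W\|,\qquad E=\|awS\|,
\]
and we extend $\phi$ and $W$ by zero to $\R\times\R_+$. By \eqref{1d}, $\|awW\|\le N$. No constant will depend on $a$ or $\Xi$.

\section{Rayleigh equation}\label{s:ray}

We begin with the Poisson equation. The next lemma also shows that little energy lies outside the jet.

\begin{lemma}\label{l:poisson}
For every $K\ge2$,
\[
\|a\nabla\phi\|\le CN,\qquad\|a\nabla\phi\|_{L^2(y>K)}\le\frac C{\log K}N .
\]
\end{lemma}

\begin{proof}
Let $\lambda(y)$ be bounded and Lipschitz, and let $q=a\lambda\phi$. Testing $\Delta\phi=W$ with $a^2\lambda^2\phi$, we get
\[
\|\nabla q\|^2=\|a'q/a\|^2+\|a\lambda'\phi\|^2-\int a\lambda Wq .
\]
Poincar\'e's inequality on $(0,\sigma a(x))$ gives
\[
\|q/a\|^2\le\sigma^2\pi^{-2}\|q_y\|^2\le\tfrac13\|q_y\|^2 .
\]
By Hardy's inequality, the last integral in the identity is at most $2\|ya\lambda W\|\,\|q_y\|$ in absolute value. Therefore
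\[
\|\nabla q\|+\|q/a\|\le C\big(\|a\lambda'\phi\|+\|ya\lambda W\|\big).
\]
The choice $\lambda=1$ proves the first claim. For the second, take $\lambda=\min\{1,\log(1+y)/\log(1+K)\}$. The right side is then at most
\[
\frac C{\log K}\big(\|a\phi/y\|+\|awW\|\big)\le\frac C{\log K}N .\qedhere
\]
\end{proof}

Lemmas \ref{l:1d} and \ref{l:poisson} imply
\begin{equation}\label{basic}
\|a\phi/w\|+\|aM/w\|+\|a\nabla M/w\|+\|awf'Z\|+\|aw(g'W_x-g'''\phi_x)\|\le CN .
\end{equation}
We now regard $L\phi=S$ as a Rayleigh equation for $\phi_x$, with the viscous terms as a source.

\begin{proposition}\label{p:ray}
We have
\[
\|a\phi_x/w\|_{L^2(y<\sigma\Xi/4)}+\|a\phi_{xx}/w\|_{L^2(y<\sigma\Xi/4)}\le\frac C\Xi(N+E).
\]
\end{proposition}

\begin{proof}
The equation reads
\begin{equation}\label{rayeq}
af'(\Delta-V)\phi_x=S+\dv(w^{-2}\nabla M)+\tfrac32(1-a')f'Z-g'W_x+g'''\phi_x .
\end{equation}
Set $\chi=\eta(y/(\sigma\Xi))$, $\mu=a\chi/w$ and $q=\mu\phi_x$. We test \eqref{rayeq} with $-T$, where
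\[
T=\tfrac12a\chi^2\phi_x=\tfrac12\chi wq\in H^1_0(D).
\]
Since $af'T=\mu^2\phi_x$, the left side gives
\[
\int\mu^2\phi_x(-\Delta+V)\phi_x=\int|\nabla q|^2+Vq^2-|\nabla\mu|^2\phi_x^2 .
\]
We have $|\nabla\mu|^2\le2\mu^2+C\Xi^{-2}a^2$. By \eqref{1d} and Lemma \ref{l:poisson}, the last expression is at least $\frac16\|q\|_{H^1}^2-C\Xi^{-2}N^2$.

On the other hand,
\[
\|T/(aw)\|+\|\nabla T/(aw)\|\le C\Xi^{-1}\|q\|_{H^1}.
\]
After one integration by parts in the viscous term, \eqref{basic} shows that the right side of \eqref{rayeq} contributes at most $C\Xi^{-1}(N+E)\|q\|_{H^1}$. Thus $\|q\|_{H^1}\le C\Xi^{-1}(N+E)$. As $q=a\phi_x/w$ for $y<\sigma\Xi/4$, the claim follows.
\end{proof}

It follows that $\phi$ is close to the boundary layer stream function
\begin{equation}\label{varphi}
\varphi(x,y)=-\int_0^y\int_{y'}^\infty W(x,y'')\,dy''\,dy' .
\end{equation}
We measure the difference by
\[
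\delta=\|a\phi_x\|+\|a(\phi_y-\varphi_y)\|+\|a\nabla\phi\|_{L^2(y>\sigma\Xi/4)} .
\]

\begin{corollary}\label{c:delta}
We have $\|a\varphi_y\|+\delta\le CN$. For every $\varepsilon>0$ there is $\Xi_\varepsilon$ such that $\delta\le\varepsilon(N+E)$ whenever $\Xi\ge\Xi_\varepsilon$.
\end{corollary}

\begin{proof}
The first claim follows from Lemma \ref{l:poisson} and the bound
\[
|\varphi_y(x,y)|\le Ce^{-y}\|wW(x,\cdot)\| .
\]
Let $2\le K\le\sigma\Xi/8$. The same two estimates show that the region $y>K$ contributes at most $CN/\log K$ to $\delta$.

Set $d=\phi-\varphi$, so that $d_{yy}=-\phi_{xx}$ in $D$. For $y<K$,
\[
d_y(x,y)=d_y(x,y+K)+\int_y^{y+K}\phi_{xx}(x,y')\,dy' .
\]
Hence
\[
\|ad_y\|_{L^2(y<K)}\le\|ad_y\|_{L^2(y>K)}+K\|a\phi_{xx}\|_{L^2(y<2K)} .
\]
Proposition \ref{p:ray} now yields
\[
\delta\le\frac C{\log K}N+\frac{CKe^{2K}}\Xi(N+E).
\]
We choose first $K$, and then $\Xi$.
\end{proof}

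\section{Prandtl equation}\label{s:pra}

In this section all functions depend on $y$ only. Given $W$ with $wW\in H^1_0(\R_+)$, define $\varphi$ by \eqref{varphi}, let $m=w^2W+6\varphi$, and set
\begin{equation}\label{Q}
\mathcal Q[W]=\int_0^\infty w^{-2}m'^2-3w^{-4}m^2-12\varphi'^2+36f'\varphi^2 .
\end{equation}
This form arises when the linearized Prandtl equation of the jet is tested with $x^2m$.

\begin{proposition}\label{p:pra}
There is $c>0$ such that $\mathcal Q[W]\ge c\|wW'\|^2$.
\end{proposition}

\begin{proof}
Both sides are continuous for the norm $\|wW'\|$, so we may take $W\in C_c^\infty(0,\infty)$. Then $\varphi$ is linear near $0$ and constant near infinity. Consequently $v=\varphi'+f\varphi$, as a function of $t=\tanh y$, extends to a smooth even function on $[-1,1]$.

We compute $I=\int mf'(W-V\varphi)\,dy$ in two ways. Since $w^{-2}m=W+3f'\varphi$, we have $W-V\varphi=w^{-2}m-4\varphi$. Therefore
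\[
I=2\int w^{-4}m^2-8\int\varphi(W+3f'\varphi)=\int2w^{-4}m^2+8\varphi'^2-24f'\varphi^2 .
\]
This shows that $\mathcal Q[W]=\int w^{-2}m'^2-\frac32I$. On the other hand, \eqref{idv} gives $m'=(2-\Lambda)v$ and
\[
I=\int m(f'v)'\,dy=-\int m'f'v\,dy=-2\int_0^1v\,(2-\Lambda)v\,dt .
\]
We conclude that
\[
\mathcal Q[W]=\int_0^1(\Lambda-2)v\;(\Lambda-5)v\,dt .
\]
For $\mu\in\{0,6,20,\dots\}$ we have $(\mu-2)(\mu-5)\ge\frac1{10}(1+\mu^2)$. Expanding $v$ in even Legendre polynomials and returning to the variable $y$, we find
\[
10\,\mathcal Q[W]\ge\|v/w\|^2+\|wv''\|^2=:A^2 .
\]

It remains to bound $W$ by $A$. From $v'=-\int_y^\infty v''$ we get $|v'|\le Ce^{-y}A$, and then $|v|\le CA$. The formulas $\varphi=w^{-2}\int_0^yw^2v$ and $\varphi'=v-f\varphi$ give $|\varphi|+|\varphi'|\le CA$. By \eqref{idv},
\[
\Gamma:=W'+fW=v''+f'v-3f'\varphi',
\]
so $\|w\Gamma\|\le CA$. Next, $W=w^{-2}\int_0^yw^2\Gamma$ gives $|W|\le Ce^{-y}A$. Finally, an integration by parts using $(w^2f)'=w^2f^2+2$ yields
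\[
\|wW'\|^2=\|w\Gamma\|^2+2\|W\|^2\le CA^2 .\qedhere
\]
\end{proof}

\begin{remark}
The separated solutions $x^k\varphi(y)$ of the linearized Prandtl equation satisfy $\Lambda v=2(1-k)v$. In the symmetric class, $k=1,-2,-9,\dots$ The first mode changes $J$, and the second translates the jet. Our norms correspond to $k=-3/2$, which lies between them.
\end{remark}

\section{Orr-Sommerfeld equation}\label{s:os}

\subsection{Proof of Proposition \ref{p:apriori}}\label{s:apr}

We test \eqref{L} with $a^2M\in H^1_0(D)$. This gives
\begin{equation}\label{energy}
\int a^2w^{-2}|\nabla M|^2+I_1+I_2=\int a^2SM-2\int aa'w^{-2}MM_x,
\end{equation}
where
\[
I_1=\int a^2f'M\,\cT Z,\qquad I_2=\int a^2(g'W_x-g'''\phi_x)M .
\]
By \eqref{basic}, the right side of \eqref{energy} is $O(EN+N^2/\Xi)$. Below, $O(*)$ denotes any quantity bounded in absolute value by $C(N\delta+N^2/\Xi)$.

\medskip\noindent
{\it Step 1 (the term $I_2$).} Integrating by parts in $x$ the terms that contain $g'$, we get
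\[
I_2=-\int aa'g'w^2W^2-6\int g'W(a^2\phi_x+2aa'\phi)-\int a^2g'''\phi_xM .
\]
Since $g'$ and $wg'''$ are bounded, $I_2=O(*)$.

\medskip\noindent
{\it Step 2 (the Rayleigh term).} The operator $\cT$ was chosen so that
\[
\int a^2\mu(y)\,h\,\cT h=-\frac32\int a^2\mu(y)\,h^2
\]
for all $h\in H^1_0(D)$ and all bounded $\mu$. Recall that $f'M=2w^{-2}M$, that $w^{-2}M=W+3f'\phi$, and that $Z=w^{-2}M-4\phi$. Therefore
\begin{equation}\label{I1}
I_1=-3\int a^2w^{-4}M^2+36\int a^2f'\phi^2-8\int a^2W\,\cT\phi .
\end{equation}
We claim that
\begin{equation}\label{claim}
\int a^2W\,\cT\phi=\frac32\int a^2\varphi_y^2+O(*).
\end{equation}
For each $x$ we have $\int W\phi\,dy=-\int\varphi_y\phi_y\,dy$. Hence the zero-order part of $\cT$ contributes
\[
\frac32\int(1-a')a^2\varphi_y^2+O(*).
\]
For the other part, set $b=a^3\eta(y/(\sigma a))$. Then $|a^3-b|\le Ca^2y$, so that
\[
\int(a^3-b)W\phi_x=O(N\delta).
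\]
Since $b$ vanishes near the upper boundary and $\phi_x=0$ on $y=0$, Rellich's identity gives
\[
\int b\,\phi_x\Delta\phi=\frac12\int b_x(\phi_y^2-\phi_x^2)-\int b_y\phi_x\phi_y .
\]
Here $|\nabla b|\le Ca^2$ everywhere, and $\nabla b=(3a^2a',0)$ for $y<\sigma\Xi/4$. The right side is thus
\[
\frac32\int a'a^2\phi_y^2+O(\delta^2)=\frac32\int a'a^2\varphi_y^2+O(*).
\]
Adding the two contributions proves \eqref{claim}.

\medskip\noindent
{\it Step 3 (conclusion).} Let $m=w^2W+6\varphi$. Then $M-m=6(\phi-\varphi)$, and $\|a(\phi-\varphi)/w\|\le2\delta$ by Lemma \ref{l:1d}. We may therefore replace $(M,\phi)$ by $(m,\varphi)$ in $\int a^2w^{-2}M_y^2$ and in the first two terms of \eqref{I1}, at the cost of $O(*)$. Similarly,
\[
\int a^2w^{-2}M_x^2=\|awW_x\|^2+O(*).
\]
Comparing with \eqref{Q}, we see that the left side of \eqref{energy} equals
\[
\|awW_x\|^2+\int_\R a^2\,\mathcal Q[W(x,\cdot)]\,dx+O(*).
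\]
Proposition \ref{p:pra} now gives
\[
N^2\le C\big(EN+N\delta+N^2/\Xi\big).
\]
By Corollary \ref{c:delta}, $N\le CE$ if $\Xi$ is large. The other two norms are bounded by \eqref{1d} and Lemma \ref{l:poisson}. \qed

\subsection{Proof of Theorem \ref{t:lin}}

{\it Step 1 (bounded width).} Let $a$ be admissible, with $a'$ compactly supported. We show that the map $W\mapsto L\phi$ is an isomorphism from $H^2\cap H^1_0(D)$ onto $L^2(D)$.

The functions $a_s=\Xi+s(a-\Xi)$, $0\le s\le1$, are admissible. The change of variable $y\mapsto y/(\sigma a_s(x))$ turns the corresponding maps into a norm-continuous family of operators on the fixed strip $\R\times(0,1)$. By \eqref{L} and \eqref{visc}, $L\phi+\Delta W$ involves only derivatives of $W$ and $\phi$ of order at most one. Proposition \ref{p:apriori} and $H^2$ regularity thus give
\begin{equation}\label{H2}
\|W\|_{H^2}\le C(a)\|L\phi\|,
\end{equation}
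uniformly in $s$. By the method of continuity, it suffices to treat $s=0$.

In that case $D$ is a straight strip, and the coefficients do not depend on $x$. The Fourier transform in $x$ gives operators
\[
L(\alpha):H^2\cap H^1_0(0,\sigma\Xi)\to L^2(0,\sigma\Xi),\qquad\alpha\in\R,
\]
which depend continuously on $\alpha$. Each is a compact perturbation of $-\pa_y^2$, so it has index zero. Each is also injective, as one sees by applying \eqref{H2} to functions whose Fourier transforms concentrate at $\alpha$. Hence each $L(\alpha)$ is invertible. The range of $W\mapsto L\phi$ therefore contains every $L^2$ function with bounded frequency support. It is closed by \eqref{H2}, so it is all of $L^2(D)$.

\medskip\noindent
{\it Step 2 (passage to the limit).} Let $a$ be given by \eqref{a}, and set
\[
a_j(x)=\Xi+\int_{-\infty}^xa'(s)\,\eta(s-j)\,ds .
\]
Then $a_j$ is admissible, $a_j'$ has compact support, $a_j\le a$, and $a_j=a$ for $x\le j$. Given $S\in\cY$, let $\phi_j$ be the solution provided by Step 1 for $a_j$ and the restriction of $S$.

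By Proposition \ref{p:apriori} and local elliptic regularity, the linear maps $S\mapsto\phi_j$ are bounded from $\cY$ to $H^4$ of any bounded part of $D$, uniformly for large $j$. Since $\cY$ is separable, there is a subsequence along which $\phi_j$ converges weakly in $H^4_{loc}(\overline D)$ for every $S$. The limit $\phi=\mathcal GS$ is linear in $S$ and satisfies the equation and the boundary conditions. By lower semicontinuity, it obeys the estimate of Proposition \ref{p:apriori}.

Finally, the boundary of $D$ is smooth uniformly in $\Xi$. For concentric discs $B$ and $B'$ of radii $1$ and $2$, the $W^{2,4}$ estimate for the Dirichlet problem gives
\[
\|\nabla\phi\|_{L^\infty(D\cap B)}\le C\big(\|\nabla\phi\|_{L^2(D\cap B')}+\|W\|_{H^1(D\cap B')}\big).
\]
As $a$ varies by a bounded factor on $B'$, this bounds $\|a\nabla\phi\|_{L^\infty}$. \qed

\section{Nonlinear problem}\label{s:non}

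\subsection{Construction of one solution}

Let $a$ be given by \eqref{a}. Let $\chi(x)$ be a smooth cut-off with values in $[0,1]$, equal to $0$ for $x\le2\Xi$ and to $1$ for $x\ge3\Xi$. By \eqref{app2}, \eqref{R} and the definition of $Q$,
\begin{equation}\label{small}
\begin{gathered}
\|\chi\,\cN(\psi_a)\|_\cY\le C\Xi^{-1/2},\qquad\|\chi\mathcal R\phi\|_\cY\le C\Xi^{-1}\|\phi\|_\cX,\\
\|\chi Q(\phi_1,\phi_2)\|_\cY\le C\Xi^{-1}\|\phi_1\|_\cX\|\phi_2\|_\cX .
\end{gathered}
\end{equation}
For large $\Xi$, the map
\[
\phi\mapsto-\mathcal G\big[\chi\big(\cN(\psi_a)+\mathcal R\phi+Q(\phi,\phi)\big)\big]
\]
is therefore a contraction of the closed unit ball of $\cX$. Let $\phi_*$ be its fixed point. By \eqref{expand}, $\cN(\psi_a+\phi_*)=0$ in $\Sigma\cap\{x>3\Xi\}$.

Set $R_0=2(6\Xi)^3$, so that $|X|>R_0/2$ implies $x>3\Xi$ in $\Sigma$. The odd extension of $\psi_a+\phi_*$ is locally $H^4$ and solves $\mathcal V=0$ for $|X|>R_0/2$. It is smooth there by elliptic regularity. We multiply it by a smooth radial function that vanishes near $\overline{B_{R_0/2}}$ and equals $1$ outside $B_{R_0}$. This gives a smooth odd function $\psi_*$ on $\R^2$ with $\mathcal V(\psi_*)\in C_c^\infty$. We choose a symmetric $\F_*\in C_c^\infty(\R^2)^2$ with $\rot\F_*=\mathcal V(\psi_*)$.

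\subsection{Perturbation of the force}

Let $\mathcal L$ be the linearization of $\mathcal V$ at $\psi_*$, and let $\mathcal B(\phi_1,\phi_2)=\{\phi_1,\Delta_X\phi_2\}_X$. For $|X|>R_0$,
\[
81r^8\mathcal L=L+\chi\mathcal R',\qquad\mathcal R'=\mathcal R+Q(\phi_*,\cdot)+Q(\cdot,\phi_*).
\]
By \eqref{small}, if $\Xi$ is large, the operator $L+\chi\mathcal R'$ has the right inverse $\mathcal G'=\mathcal G(I+\chi\mathcal R'\mathcal G)^{-1}$. We now fix $\Xi$, and allow constants to depend on it.

Let $\Sigma_0=\Sigma\cap\{|X|>R_0\}$. Define Banach spaces $\mathbb X$ and $\mathbb Y$ of odd functions on $\R^2$ by
\begin{align*}
\|\phi\|_{\mathbb X}&=\|\phi\|_{H^3(B_{4R_0})}+\|x\nabla\phi\|_{L^2\cap L^\infty(\Sigma_0)}+\sum_{j=0,1}\|xw\nabla^j\Delta\phi\|_{L^2(\Sigma_0)},\\
\|S\|_{\mathbb Y}&=\|S\|_{L^2(B_{4R_0})}+\|xwr^8S\|_{L^2(\Sigma_0)} .
\end{align*}
The norms on $B_{4R_0}$ are taken in the variable $X$, and those on $\Sigma_0$ in the variable $\zeta$. Since $81r^8\mathcal B=Q$, the map $\mathcal B:\mathbb X\times\mathbb X\to\mathbb Y$ is bounded.

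\begin{lemma}\label{l:fred}
There are a finite-dimensional space $\mathcal E_0$ of odd functions in $C_c^\infty(\R^2)$, and bounded linear maps $\mathcal K:\mathbb Y\to\mathbb X$ and $\Pi:\mathbb Y\to\mathcal E_0$, such that $\mathcal KS\in H^4_{loc}$ and $\mathcal L\mathcal KS=S+\Pi S$ for all $S\in\mathbb Y$.
\end{lemma}

\begin{proof}
Take a smooth radial partition of unity $\vartheta_1+\vartheta_2=1$, with $\vartheta_1$ supported in $B_{3R_0}$ and $\vartheta_2$ supported outside $B_{2R_0}$. Take smooth radial functions $\tilde\vartheta_i$ equal to $1$ on the support of $\vartheta_i$. We require that $\tilde\vartheta_1\in C_c^\infty(B_{4R_0})$ and that $\tilde\vartheta_2$ vanish near $\overline{B_{R_0}}$.

Let $\mathcal G_0$ be the inverse of $-\Delta_X^2$ in $B_{4R_0}$, with $\phi=\Delta_X\phi=0$ on the boundary. Set
\[
\mathcal K_0S=\tilde\vartheta_1\,\mathcal G_0(\vartheta_1S)+\tilde\vartheta_2\,\mathcal G'(81r^8\vartheta_2S),
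\]
where the second term is extended from $\Sigma_0$ as an odd function. Then $\mathcal K_0$ is continuous from $\mathbb Y$ to $\mathbb X$ and to $H^4_{loc}$, and $\mathcal L\mathcal K_0=I+\mathcal C$.

The error $\mathcal CS$ is supported in $\overline{B_{4R_0}}$. It involves at most three derivatives of functions that are bounded in $H^4$ by $C\|S\|_{\mathbb Y}$, with smooth coefficients. Hence $\mathcal C$ is compact on $\mathbb Y$, and the range of $I+\mathcal C$ is closed and of finite codimension. Odd test functions are dense in $\mathbb Y$, so finitely many of them span a complement $\mathcal E_0$ of this range.

Let $-\Pi$ be the projection onto $\mathcal E_0$ along the range. We obtain $\mathcal K$ by composing $I+\Pi$, a bounded right inverse of $I+\mathcal C$ on its range, and $\mathcal K_0$.
\end{proof}

Let $\G$ be as in Theorem \ref{main}. Then $\|\rot\G\|_{\mathbb Y}\le C(R)\|\G\|_{H^1}$. If $\epsilon$ is small, the contraction principle gives a small solution $\phi\in\mathbb X$ of
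\[
\phi=\mathcal K\big(\rot\G-\mathcal B(\phi,\phi)\big).
\]
It is Lipschitz in $\G$ and vanishes for $\G=0$. The function $\psi=\psi_*+\phi$ satisfies
\[
\mathcal V(\psi)=\rot\F_*+\rot\G+\Pi\big(\rot\G-\mathcal B(\phi,\phi)\big).
\]
Choose a linear right inverse of $\rot$ on $\mathcal E_0$, with values in symmetric test fields, and let $\mathcal E$ be its range. Applying it to the last term defines $\mathbf E(\G)$. Then \eqref{vort} holds with $\F=\F_*+\G+\mathbf E(\G)$, and $\psi$ is smooth by elliptic regularity.

\subsection{End of the proof of Theorem \ref{main}}

Let $u=\nabla^\perp\psi$. By \eqref{app1} and the definitions of $\cX$ and $\mathbb X$, we have $|\nabla(\psi-\Psi)|\le C/r$ in $\Sigma_0$. Since $|\nabla_Xh|=|\nabla h|/(3r^2)$ for any function $h$, and $r^3=|X|$, this proves \eqref{asymp}. In particular, $|u|\le C|X|^{-1/3}$.

The vorticity is square integrable, because
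\[
\int_{|X|>R_0}|\Delta_X\psi|^2\,dX=2n\int_{\Sigma_0}\frac{|\Delta\psi|^2}{9r^4}\,dx\,dy<\infty
\]
by \eqref{app1}. We apply the identity $\|\nabla_Xh\|^2=\|\rot h\|^2+\|\dv h\|^2$ to cut-offs $h$ of $u$ at scale $\rho$, and let $\rho\to\infty$. As $u$ is bounded, this gives $\nabla_Xu\in L^2$.

It remains to compute the total force. For $n\ge2$ it vanishes by symmetry. For $n=1$, symmetry gives $\int F_2=0$. Let $\mathbf v$ be a divergence-free test field equal to $\mathbf e_1$ near the origin, and let $\mathbf v_\rho=\mathbf v(\cdot/\rho)$. For large $\rho$,
\begin{equation}\label{momentum}
\int F_1\,dX=-\int u\cdot\Delta_X\mathbf v_\rho\,dX-\int u\otimes u:\nabla_X\mathbf v_\rho\,dX .
\end{equation}
The first term on the right is $O(\rho^{-1/3})$. By \eqref{asymp},
\[
u=\frac{f'(y)}{3x}\,\mathbf e_1+O(|X|^{-2/3}).
\]
Moreover, $dX=9r^4\,dx\,dy$ and $\int_\R f'^2\,dy=16/3$. Consider the measures $\rho^{-1}u\otimes u\,dX$, transported by the map $X\mapsto X/\rho$. On compact subsets of $\R^2\setminus\{0\}$, they converge to $\frac{16}9\,\mathbf e_1\otimes\mathbf e_1$ times the length measure of the positive axis. Letting $\rho\to\infty$ in \eqref{momentum}, we obtain
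\[
\int F_1\,dX=-\frac{16}9\int_0^\infty\pa_1\mathbf v_1(X_1,0)\,dX_1=\frac{16}9=J .
\]
This proves Theorem \ref{main}. \qed

\end{document}
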